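\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\Ff}{\mathfrak{f}}
\newcommand{\Fl}{\mathfrak{l}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Ker}{\operatorname{Ker}}
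\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\ps}[1]{[\![#1]\!]}

\title[Prime Ideals of Iwasawa Algebras]{Prime Ideals of Iwasawa Algebras of Chevalley Groups over a Local Field of Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the closed prime ideals of the mod $p$ Iwasawa algebra of every open subgroup of $\bG(\BF_q\ps{t})$, where $\bG$ is a simply connected almost simple Chevalley group. For some types the primes $2$ and $3$ are excluded. This solves the equal characteristic case of the problem on two-sided ideals which Ardakov and Brown \cite{AB} posed for $p$-adic analytic groups. For a principal congruence subgroup, the non-zero closed prime ideals are the kernels of tensor products of evaluation representations, and the quotient by any non-zero closed ideal satisfies a polynomial identity.

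As an application, we show that this algebra acts faithfully on every non-trivial smooth mod $p$ representation of $\bG(\BF_q(\!(t)\!))$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a non-archimedean local field of residue characteristic $p$, and let $k$ be a finite field of characteristic $p$. For a compact open subgroup $G$ of a semisimple group over $F$, the Iwasawa algebra
\[
k\ps{G}:=\varprojlim_{N} k[G/N],
\]
with $N$ running over the open normal subgroups, acts on all smooth representations of $G$ over $k$. Its closed two-sided ideals are exactly the annihilators of such representations.

For $p$-adic $F$, the problem of describing the two-sided ideals was put forward by Ardakov and Brown \cite[\S 6]{AB}. They asked whether, for almost simple uniform $G$, the maximal ideal is the only non-zero prime ideal. Work on this problem includes the study of reflexive ideals by Ardakov, Wei and Zhang \cite{AWZ} and Ardakov's classification of the prime ideals for nilpotent groups \cite{A}. With coefficients of characteristic zero, Ardakov and Wadsley \cite{AW} proved that Verma modules are faithful, and Mann \cite{Ma} treated generalised Verma modules.

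Here we solve the problem for $F=\BF_q(\!(t)\!)$ and split groups. To our knowledge, neither the prime ideals nor the size of the proper quotients had been determined for any semisimple group over such a field. The tools of the papers above are not available, because $G$ now contains infinite elementary abelian $p$-groups. In particular, $k\ps{G}$ is not noetherian and has zero divisors, however small $G$ is. The answer is different as well: for $G\subset \mathrm{SL}_n(\BF_q\ps{t})$, the kernel of $\BF_p\ps{G}\to \mathrm{M}_n(\BF_q\ps{t})$ is a non-zero prime ideal of infinite codimension.

Let $\CO=\BF_q\ps{t}$, and let $\bG$ be a split, simply connected, almost simple algebraic group over $\BF_p$. Throughout we assume that
\begin{equation}\label{hyp}
\begin{gathered}
\text{$p\neq 2$ if $\bG$ is of type $A_1$, $B_n$, $C_n$ or $F_4$, and}\\
\text{$p\neq 2,3$ if $\bG$ is of type $G_2$.}
\end{gathered}\tag{$*$}
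\end{equation}
We fix $m\geq 1$ and set
\[
G:=\Ker\big(\bG(\CO)\to\bG(\CO/t^m)\big),\qquad \Lambda:=k\ps{G}.
\]
Let $G=U^-TU$ be the Iwahori decomposition. Our main result is the following classification.

\begin{thmA}[Theorem \ref{thm:primes}]\label{thm:A}
The ring $\Lambda$ is prime. Its non-zero closed prime ideals are precisely the kernels of the evaluation representations
\[
L(\lambda_1)^{\iota_1}\otimes_A\cdots\otimes_A L(\lambda_n)^{\iota_n},\qquad n\geq 0 .
\]
Two of these have the same kernel if and only if their highest weights $\prod_j\iota_j\circ\lambda_j\colon T\to A^\times$ have the same kernel in $k\ps{T}$.
\end{thmA}

In this statement $A$ varies over the complete noetherian local $k$-algebras which are domains with finite residue field. The $\iota_j\colon\CO\to A$ are continuous injective ring homomorphisms, no two of which differ by a power of Frobenius. The $\lambda_j$ are dominant weights, and $L(\lambda)^\iota$ denotes $L(\lambda)\otimes_{\BF_p}A$ with the action through $\iota$, where $L(\lambda)$ is the simple $\bG$-module of highest weight $\lambda$. For instance, one can take $A=\BF_q\ps{z_1,\ldots,z_n}$ and $\iota_j(t)=z_j$ when $k\subset\BF_q$. In Theorem \ref{thm:open} we extend the classification to all open subgroups of $\bG(\CO)$.

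The shape of Theorem \ref{thm:A} has several precedents. The passage from prime ideals to highest weights parallels Duflo's theorem for enveloping algebras \cite{D}. Tensor products of twists by field homomorphisms are familiar from the work of Borel and Tits \cite{BT}, and from the representation theory of loop algebras and their hyperalgebras \cite{CP,JM}. Those descriptions concern representations which are assumed to be finite-dimensional. The main task here is to derive finiteness from the existence of a single non-zero relation in $\Lambda$. This works for arbitrary closed ideals.

\begin{thmA}[Theorems \ref{thm:nil} and \ref{thm:PI}]\label{thm:B}
Let $I\neq 0$ be a closed two-sided ideal of $\Lambda$.
\begin{enumerate}
\item[(i)] The ideal $I$ contains a power of the augmentation ideal of $k\ps{U}$, and likewise for $U^-$.
\item[(ii)] The ideal $I$ contains a power of $J_d$, for some $d\geq 0$. In particular, $\Lambda/I$ satisfies a polynomial identity.
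\end{enumerate}
\end{thmA}

The ideal $J_d$ is the common kernel of the universal tensor products of at most $d$ fundamental representations, see Section \ref{sec:HC}. The closest earlier result we know of concerns Lie algebras in characteristic zero: Biswal and Sierra \cite{BS} proved that the proper quotients of the enveloping algebra of a loop algebra have polynomial growth. Theorem \ref{thm:B} has the following consequence.

\begin{corA}[Corollary \ref{cor:smooth}]\label{cor:C}
Every smooth representation of $\bG(F)$ over $k$ with non-trivial action is a faithful $\Lambda$-module.
\end{corA}

The first section contains a criterion for an ideal to vanish. We regard elements of $\Lambda$ as measures and integrate analytic functions against them. Invariance under $G$ is then expressed through all Taylor coefficients of the translation action, that is, through the hyperalgebra instead of the Lie algebra. Linden \cite[\S\S 1.6, 3.2]{Li} uses the hyperalgebra in this way for locally analytic representations in positive characteristic. We need a version for several independent copies of $\CO$. It shows that no non-zero ideal annihilates a simple root coordinate of the flag variety.

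The second section proves part (i) of Theorem \ref{thm:B}. The criterion implies that the universal highest weight module of $\Lambda/I$ is finite over $k\ps{T}$, as is the case for the global Weyl modules of Chari and Pressley \cite{CP}. A counting argument then produces a relation supported on the torus. We show that such a relation is incompatible with long non-zero products in a root subgroup.

In the third section we deduce Theorem \ref{thm:A} and part (ii) of Theorem \ref{thm:B} by means of the Harish-Chandra projection. The last section deals with open subgroups of $\bG(\CO)$ and with Corollary \ref{cor:C}.

\subsection*{Notation and Conventions}

From now on $F=\BF_q(\!(t)\!)$. For a profinite space $X$, let $C(X,k)$ be the algebra of locally constant functions. A unital subalgebra which separates points equals $C(X,k)$.

For a profinite group $H$, the algebra $k\ps{H}$ is the dual of $C(H,k)$, and $\omega(H)$ denotes its augmentation ideal. An element $\mu\in k\ps{H}$ can be evaluated on any continuous function $\varphi$ with values in a profinite $k$-vector space or in $k(\!(z)\!)$. We write $\mu(\varphi)=\int\varphi\,d\mu$. A subset of $k\ps{H}$ \emph{kills} $\varphi$ if all of its elements vanish on $\varphi$.

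Products of closed ideals and submodules are always understood to be closed products. The ring $\Lambda$ is local with maximal ideal $\Fm:=\omega(G)$. Nakayama's lemma is used in its form for profinite modules.

We fix a split maximal torus $\bT\subset\bG$, a set $\Delta$ of simple roots, the corresponding maximal unipotent subgroups $\bU$ and $\bU^-$, and a Chevalley system of root homomorphisms $u_\beta$, see \cite{St}. The groups $T$, $U$, $U^-$ are the intersections with $G$, and $U_\beta:=u_\beta(t^m\CO)$. The fundamental weights $\varpi_\alpha$ identify $T$ with $(1+t^m\CO)^\Delta$. For every root $\beta$ and $b,x\in t^m\CO$, a computation in $\mathrm{SL}_2$ gives
\begin{equation}\label{sl2}
u_\beta(b)\,u_{-\beta}(x)=u_{-\beta}(x/s)\,\beta^\vee(s)\,u_\beta(b/s),\qquad s=1+bx. \tag{$**$}
\end{equation}
Assumption \eqref{hyp} enters through two facts only. The structure constant $N_{\beta,\gamma}$ is non-zero in $\BF_p$ whenever $\beta+\gamma$ is a root. Moreover $\alpha(T)=1+t^m\CO$, for $\alpha\in\Delta$, since the pairing of $\alpha$ with some coroot is prime to $p$.

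\section{Measures and Analytic Functions}\label{sec:1}

In this section and the next we assume that $k$ contains a copy of $\BF_q$. Each embedding $\sigma\colon\BF_q\to k$ defines
\[
\iota_\sigma\colon\CO\longrightarrow k\ps{z},\qquad \sum a_it^i\longmapsto\sum\sigma(a_i)z^i ,
\]
and together these maps identify $k\otimes_{\BF_p}\CO$ with $\prod_\sigma k\ps{z}$.

\subsection{An Identity Theorem}

Fix $\sigma$. Let $S=k\ps{z_1,\ldots,z_n}$, and let $\iota_j\colon\CO\to S$ be the map $\iota_\sigma$ followed by $z\mapsto z_j$.

\begin{lemma}\label{lem:identity}
Let $\Phi$ be a formal power series over $S$ in variables $X_{ij}$, for $1\leq i\leq r$ and $1\leq j\leq n$. If $\Phi$ vanishes at $X_{ij}=\iota_j(x_i)$, for all $x_1,\ldots,x_r\in t^m\CO$, then $\Phi=0$.
\end{lemma}

\begin{proof}
By induction on $r$ it suffices to treat $r=1$. Suppose that $\Phi=\sum_{\ul a}\Phi_{\ul a}X^{\ul a}\neq 0$. Choose positive real numbers $w_1,\ldots,w_n$ which are linearly independent over $\mathbb{Q}$, and let $w$ be the monomial valuation on $S$ with $w(z_j)=w_j$. Among the $\ul a$ with $\Phi_{\ul a}\neq0$, let $\ul b$ be the one for which $w(z^{\ul b})$ is least. There is $\delta>0$ such that $w(z^{\ul a})\geq w(z^{\ul b})+\delta$ for all the others.

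Take $x_1=t^N$ with $N\geq m$ and $N\delta>w(\Phi_{\ul b})$. In $\sum_{\ul a}\Phi_{\ul a}z^{N\ul a}$, the term of index $\ul b$ then has strictly smaller valuation than all other terms. Hence the sum is non-zero.
\end{proof}

\subsection{A Faithfulness Criterion}

For $\alpha\in\Delta$, the coordinate along $U_{-\alpha}$ is a homomorphism $x_\alpha\colon U^-\to t^m\CO$. We extend it to $G$ by $x_\alpha(u^-\tau u):=x_\alpha(u^-)$. This is the restriction of a non-constant regular function on the big cell of $\bG$. The kernel of $x_\alpha$ in $U^-$ is normalized by $U_\alpha$. Therefore \eqref{sl2} gives, for $b\in t^m\CO$ and $g\in G$,
\begin{equation}\label{eq:moebius}
x_\alpha\big(u_{-\alpha}(b)g\big)=x_\alpha(g)+b,\qquad
x_\alpha\big(u_{\alpha}(b)g\big)=\frac{x_\alpha(g)}{1+b\,x_\alpha(g)} .
\end{equation}

\begin{proposition}\label{prop:faithful}
Let $I\subset\Lambda$ be a two-sided ideal which kills $\iota_\sigma\circ x_\alpha$, for some $\sigma$ and some $\alpha\in\Delta$. Then $I=0$.
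\end{proposition}

\begin{proof}
We write $x=x_\alpha$ and $\iota=\iota_\sigma$. If $I$ kills a function, it also kills all left and right translates of that function. The first formula in \eqref{eq:moebius} thus shows that $I$ kills the constants. The second shows that, for $\mu\in I$ and all $b\in t^m\CO$,
\[
\sum_{i\geq 0}(-\iota(b))^i\,\mu\big((\iota\circ x)^{i+1}\big)=0 .
\]
By Lemma \ref{lem:identity}, $I$ kills all powers of $\iota\circ x$. On a compact subset of $k(\!(z)\!)$, every continuous $k(\!(z)\!)$-valued function is a uniform limit of polynomials \cite{K}. Hence $I$ kills $\psi\circ x$, for all $\psi\in C(t^m\CO,k)$. In particular, it kills the $S$-valued function $\prod_{j=1}^n\iota_j\circ x$, for every $n$. Translating again, we obtain
\begin{equation}\label{eq:diag}
\int\prod_{j=1}^n\iota_j\big(x(agb)\big)\,d\mu(g)=0\qquad\text{for all $\mu\in I$ and $a,b\in G$.}
\end{equation}

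We now let $a$ and $b$ depend on $j$. The root coordinates and the functions $\varpi_\alpha-1$ on the big cell form a system $c$ of local parameters of $\bG$ at $1$. They define a bijection $c\colon G\to(t^m\CO)^{\dim\bG}$. Taylor expansion at $(1,1,1)$ yields a power series $\Theta$ over $\BF_p$ with $x(agb)=\Theta(c(a),c(g),c(b))$, for all $a,g,b\in G$. Let $X_j$ and $Y_j$ be tuples of variables. Integrating coefficientwise, we define
\[
\Phi:=\int\prod_{j=1}^n\Theta\big(X_j,\iota_j(c(g)),Y_j\big)\,d\mu(g)\in S\ps{X_1,Y_1,\ldots,X_n,Y_n}.
\]
By \eqref{eq:diag} and Lemma \ref{lem:identity} we have $\Phi=0$. Substituting $X_j=\iota_j(c(a_j))$ and $Y_j=\iota_j(c(b_j))$ gives
\[
\int\prod_{j=1}^n\iota_j\big(x(a_jgb_j)\big)\,d\mu(g)=0\qquad\text{for all $a_j,b_j\in G$.}
\]
Compare coefficients in $z_1,\ldots,z_n$ and let $n$ vary. It follows that $\mu$ kills the unital subalgebra of $C(G,k)$ generated by the coefficients of the functions $g\mapsto\iota(x(agb))$, for $a,b\in G$.

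It remains to see that these functions separate points. Consider the elements $h\in\bG(F)$ for which $x(ahb)=x(ab)$ holds as an identity of rational functions in $(a,b)$. They form a normal subgroup, which is proper because $x$ is not constant. This subgroup is therefore central, and so it has order prime to $p$. If $g,g'\in G$ are not separated, then $g^{-1}g'$ lies in this subgroup, since $G$ is Zariski dense in $\bG_F$. As $G$ is a pro-$p$ group, we get $g=g'$. Hence $\mu=0$.
\end{proof}

\section{Nilpotence of the Unipotent Subgroups}\label{sec:2}

We fix a closed two-sided ideal $I$ with $0\neq I\neq\Lambda$, and set
\[
R:=\Lambda/I,\qquad M:=R/R\,\omega(U).
\]
Since $T$ normalizes $U$, the space $M$ is a $(\Lambda,k\ps{T})$-bimodule.

\subsection{The Height Filtration}

For $j\geq0$, let $\Ff_j\subset k\ps{U}$ be the closed span of the products $(u_1-1)\cdots(u_l-1)$ with $l\geq 0$, $u_i\in U_{\beta_i}$ and $\sum_i\hgt(\beta_i)\geq j$. Then $\Ff_i\Ff_j\subset\Ff_{i+j}$ and $\Ff_1=\omega(U)$. If $h$ is the height of the highest root, we have $\omega(U)^j\subset\Ff_j$ and $\Ff_{hj}\subset\omega(U)^j$. In particular the $\Ff_j$ tend to $0$.

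Let $\gr=\bigoplus_j\Ff_j/\Ff_{j+1}$. For $\beta>0$ and $x\in t^m\CO$, let $X_\beta(x)\in\gr_{\hgt(\beta)}$ be the class of $u_\beta(x)-1$. This class is additive and continuous in $x$. We extend $X_\beta$ linearly to $k\otimes_{\BF_p}t^m\CO=\prod_\sigma z^mk\ps{z}$.

\begin{lemma}\label{lem:gr}
\begin{enumerate}
\item[(i)] The space $\gr_j$ is topologically spanned by the products of elements $X_\beta(x)$ of total height $j$.
\item[(ii)] For fixed $\beta$, the $X_\beta(x)$ commute and satisfy $X_\beta(x)^p=0$.
\item[(iii)] We have $[X_\beta(x),X_\gamma(y)]=N_{\beta,\gamma}X_{\beta+\gamma}(xy)$ if $\beta+\gamma$ is a root. Otherwise the commutator vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds by definition, and (ii) holds because $U_\beta$ is abelian of exponent $p$. For (iii), apply Chevalley's commutator formula to $uu'-u'u=([u,u']-1)u'u$. The roots $i\beta+j\gamma\neq\beta+\gamma$ occurring in that formula have larger height and do not contribute.
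\end{proof}

By (iii), the factors of a product of elements $X_\beta(x)$ may be permuted at the cost of adding products with fewer factors. The same definitions and statements apply to $U^-$, with $X_{-\beta}$ in place of $X_\beta$. In that case the map $\mu\mapsto(\mu(\iota_\sigma\circ x_\alpha))_{\alpha,\sigma}$ induces an isomorphism
\begin{equation}\label{eq:gr1}
\gr_1\overset{\cong}{\longrightarrow}\bigoplus_{\alpha\in\Delta}\prod_\sigma z^mk\ps{z},
\end{equation}
whose inverse is $\sum_\alpha X_{-\alpha}$.

\subsection{Finiteness of the Universal Highest Weight Module}

\begin{proposition}\label{prop:finite}
The right $k\ps{T}$-module $M$ is finitely generated.
\end{proposition}

\begin{proof}
By Nakayama's lemma we have to show that $\overline M:=M/M\omega(T)$ is finite. We identify $G/TU$ with $U^-$. Then $\overline M=k\ps{U^-}/\Fl$, where $\Fl\subset\omega(U^-)$ is the image of $I$. This is a closed left ideal which is stable under conjugation by $T$.

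Let $\Fl_1$ be the image of $\Fl$ in \eqref{eq:gr1}. By Proposition \ref{prop:faithful}, its projection to each factor $(\alpha,\sigma)$ is non-zero. An element $\tau\in T$ acts on the summand of index $\alpha$ as multiplication by $\alpha(\tau)^{-1}$.

Fix $\alpha$, and choose $\tau_{\alpha'}\in T$ with $\alpha'(\tau_{\alpha'})=1\neq\alpha(\tau_{\alpha'})$ for each simple root $\alpha'\neq\alpha$. The operator $\prod_{\alpha'}(\tau_{\alpha'}-1)$ is injective on each factor $(\alpha,\sigma)$ and annihilates all other factors. Moreover, since $\alpha(T)=1+t^m\CO$, the $k$-span of the operators $\tau-1$ contains the multiplication by any element of $\prod_\sigma z^mk\ps{z}$ on the summand $\alpha$. Consequently $\Fl_1$ contains an open subspace of each factor. Thus $\Fl_1$ is open.

We give $\overline M$ the quotient of the height filtration, and let $v\in\gr\overline M$ be the class of $1$. We have just shown that $X_{-\alpha}(x)v=0$, for $\alpha\in\Delta$ and all sufficiently small $x$. By Lemma \ref{lem:gr} (iii) and induction on the height, there is $N\geq m$ such that $X_{-\beta}(t^N\CO)v=0$, for all $\beta>0$.

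Let $\Omega$ be an $\BF_p$-basis of a complement of $t^N\CO$ in $t^m\CO$. Consider a product of factors $X_{-\beta}(x)$, with $x\in\Omega\cup t^N\CO$, applied to $v$. If some $x$ lies in $t^N\CO$, or if some factor occurs $p$ times, then reordering expresses it through shorter products. Hence $\gr\overline M$ is spanned by finitely many elements. As the filtration tends to $0$, the module $\overline M$ is finite.
\end{proof}

\subsection{A Relation on the Torus}

A map from an abelian group to an $\BF_p$-vector space is called \emph{polynomial of degree $\leq d$} if all of its $(d+1)$-fold differences vanish.

\begin{lemma}\label{lem:count}
For every $d\geq 0$, there exists a non-zero element $a=\sum_sc_s[s]$ of the group ring $\BF_p[1+t^{2m}\CO]$ such that
\[
\sum_sc_s\,P(s-1,s^{-1}-1)=0,
\]
for all polynomial maps $P$ of degree $\leq d$ on the additive group $(t^{2m}\CO)^2$.
\end{lemma}

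\begin{proof}
For $J\subset\{1,\ldots,N\}$, let $s_J=\prod_{j\in J}(1+t^{2m+j})$. These $2^N$ elements are distinct, as one sees from the least index at which two subsets differ. Each $s_J$ is a polynomial of degree $O(N^2)$, and so is $s_J^{-1}s_{\{1,\ldots,N\}}$. Hence the points $(s_J-1,s_J^{-1}-1)$ span an $\BF_p$-vector space $W$ of dimension $O(N^2)$.

The quotient $\BF_p[W]/\omega(W)^{d+1}$ has dimension $O(N^{2d})$. For large $N$, the classes of the $2^N$ points in it are therefore linearly dependent. Any non-trivial relation has the required property.
\end{proof}

\begin{proposition}\label{prop:torus}
There is a non-zero $a\in\BF_p[1+t^{2m}\CO]$ such that, for every root $\beta$, the element $a_\beta:=\beta^\vee(a)\in k[T]$ acts nilpotently on the left of $M$.
\end{proposition}

\begin{proof}
Let $M$ be generated by $r$ elements over $k\ps{T}$, and let $a$ be as in Lemma \ref{lem:count} for $d=3r$. Consider a representation $\rho$ of the abstract group $G$, of dimension $\leq r$ over a field of characteristic $p$. Each $U_{\pm\beta}$ acts by commuting unipotent matrices. Hence $x\mapsto\rho(u_{\pm\beta}(x))$ is polynomial of degree $\leq r$.

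For $s\in1+t^{2m}\CO$, put $y=s-1$ and $y'=s^{-1}-1$. Then \eqref{sl2} with $b=t^m$ reads
\[
\beta^\vee(s)=u_{-\beta}(t^{-m}y')\,u_\beta(t^m)\,u_{-\beta}(t^{-m}y)\,u_\beta\big(-t^m(1+y')\big).
\]
The image of the right hand side under $\rho$ is polynomial of degree $\leq3r$ in $(y,y')$. Therefore $\rho(a_\beta)=0$.

This applies to the fibre of $M$ at any prime ideal of $k\ps{T}$, closed or not. Let $C$ be the commutative ring of endomorphisms of $M$ generated by $a_\beta$ and the right action of $k\ps{T}$. Since $M$ is a faithful and finitely generated $C$-module, its fibre at each prime ideal of $C$ is non-zero. This fibre is annihilated by $a_\beta$. Hence $a_\beta$ lies in all prime ideals of $C$ and is nilpotent.
\end{proof}

We will use the following observation twice. If a two-sided ideal $I'\subset R$ annihilates $M$, then $I'\subset R\,\omega(U)$. By induction it follows that
\begin{equation}\label{eq:powers}
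(I')^j\subset I'\,R\,\omega(U)^{j-1}=I'\,\omega(U)^{j-1}\subset R\,\omega(U)^j\qquad\text{for all $j\geq1$.}
\end{equation}

\subsection{The Nilpotence Theorem}

\begin{theorem}\label{thm:nil}
There exists $c\geq 1$ such that $\omega(U)^c\subset I$ and $\omega(U^-)^c\subset I$.
\end{theorem}

\begin{proof}
By symmetry it suffices to consider $U$. We set
\[
B_j:=R\Ff_j/(\Fm R\Ff_j+R\Ff_{j+1}),\qquad B:=\bigoplus_{j\geq0}B_j .
\]
Then $B$ is a graded right $\gr$-module, generated by the class $v\in B_0$ of $1$. Suppose that $B_j=0$ for all $j\geq c$. Nakayama's lemma gives $R\Ff_j=R\Ff_{j+1}$ for these $j$. Hence $R\Ff_c=0$, and the theorem follows. We therefore assume that infinitely many $B_j$ are non-zero, and derive a contradiction.

First we find long non-zero products for a single root. Suppose that there is $l$ such that $vX_\beta(x_1)\cdots X_\beta(x_l)=0$, for all $\beta>0$ and all $x_i$. Any sufficiently long product contains $l$ factors belonging to the same root. Moving them to the front expresses it through shorter products. Then $B$ is topologically spanned by products of bounded length, contrary to our assumption.

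Hence, for some $\beta>0$, there are arbitrarily long non-zero products of the form $vX_\beta(x_1)\cdots X_\beta(x_l)$. Their factors commute. After decomposing the $x_i$ in $\prod_\sigma z^mk\ps{z}$ and passing to subproducts, we may assume that all $x_i$ lie in the factor of one fixed $\sigma$. We write $e_i:=X_\beta(z^{m+i})$, for $i\geq0$, with $z^{m+i}$ taken in this factor. For every $l$, we then have a non-zero continuous linear map
\[
\theta_l\colon k\ps{z_1,\ldots,z_l}\longrightarrow B_{l\hgt(\beta)},\qquad z_1^{i_1}\cdots z_l^{i_l}\longmapsto v\,e_{i_1}\cdots e_{i_l}.
\]

Next we bring in the torus, which acts on each $B_j$ by right multiplication. We have $u_\beta(x)\tau=\tau u_\beta(\beta(\tau)^{-1}x)$, and the left action of $T$ on $B_j$ is trivial. Let $a=\sum_sc_s[s]$ be as in Proposition \ref{prop:torus}. With the maps $\iota_j$ of Section \ref{sec:1}, it follows that
\[
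\theta_n(f)\,a_\beta=\theta_n(g_nf),\qquad\text{where }\ g_n:=\sum_sc_s\prod_{j=1}^n\iota_j(s^{-2}).
\]
There is $n\geq1$ with $g_n\neq0$. Otherwise $\sum_sc_s\psi(s)$ would vanish for every polynomial $\psi$ in the coefficients of $\iota_\sigma(s^{-2})$. But $s\mapsto s^{-2}$ is injective on $1+t^{2m}\CO$, so this would force $a=0$. We fix such an $n$.

Apply \eqref{eq:powers} to the annihilator of $M$. By Proposition \ref{prop:torus}, there is $e\geq 1$ such that $Ra_\beta^e\subset R\Ff_{n\hgt(\beta)+1}$. Then $a_\beta^e$ annihilates $B_{n\hgt(\beta)}$ from the right. Thus the non-zero power series $g:=g_n^e$ satisfies
\begin{equation}\label{eq:killed}
\theta_n(gf)=0\qquad\text{for all $f\in k\ps{z_1,\ldots,z_n}$.}
\end{equation}
Let $\gamma z^{\ul b}$, with $\gamma\in k^\times$, be the term of $g$ whose exponent is lexicographically least.

Now let $l>n$, and choose a continuous linear form $\ell$ with $\ell\circ\theta_l\neq0$. The function
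\[
\phi(i_1,\ldots,i_l):=\ell(v\,e_{i_1}\cdots e_{i_l})
\]
is non-zero, and it has finite support by continuity. By Lemma \ref{lem:gr} (ii), it is symmetric and vanishes whenever an index is repeated $p$ times. Let $(i_1,\ldots,i_l)$ be the lexicographically largest element of its support. Then $i_1\geq\ldots\geq i_l$, and no value occurs more than $p-1$ times. Therefore
\[
l-n+1\leq(p-1)(i_n+1).
\]
For large $l$ we thus have $i_j\geq b_j$, for $j=1,\ldots,n$. Put $f=z_1^{i_1-b_1}\cdots z_n^{i_n-b_n}$. Every term of $gf$ other than $\gamma z_1^{i_1}\cdots z_n^{i_n}$ has lexicographically larger exponent. By the maximality of $(i_1,\ldots,i_l)$ we obtain
\[
\ell\big(\theta_n(gf)\,e_{i_{n+1}}\cdots e_{i_l}\big)=\gamma\,\phi(i_1,\ldots,i_l)\neq0 .
\]
This contradicts \eqref{eq:killed}.
\end{proof}

\begin{remark}
Proposition \ref{prop:finite} and Theorem \ref{thm:nil} can be checked after a finite extension of $k$. They therefore hold for every finite field $k$ of characteristic $p$. From now on we drop the assumption that $k$ contains $\BF_q$.
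\end{remark}

\section{The Closed Prime Ideals}

\subsection{Evaluation Representations}

We call injective ring homomorphisms $\iota_1,\ldots,\iota_n$ from $\CO$ to a domain \emph{independent} if $\iota_j\neq\iota_i^{p^e}$, for all $i\neq j$ and $e\geq0$.

\begin{lemma}[Artin]\label{lem:artin}
Let $\iota_1,\ldots,\iota_n$ be independent homomorphisms into a field $E$. Then $(\iota_1,\ldots,\iota_n)(t^m\CO)$ is Zariski dense in affine $n$-space over $E$.
\end{lemma}

\begin{proof}
Additive maps into a field which satisfy a non-zero polynomial relation also satisfy a non-zero additive polynomial relation \cite[VI, \S 12]{La}. In our case this would be a linear relation on $t^m\CO$ between the pairwise distinct ring homomorphisms $\iota_j^{p^e}$. Since $\iota_j(t^m)\neq0$, it would yield a non-trivial linear relation on $\CO$. This contradicts the linear independence of characters.
\end{proof}

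\begin{definition}
Let $A$ be a complete noetherian local $k$-algebra which is a domain with finite residue field. Let $\iota_1,\ldots,\iota_n\colon\CO\to A$ be continuous and independent, and let $\lambda_1,\ldots,\lambda_n$ be dominant weights. We call the continuous representation
\[
V=L(\lambda_1)^{\iota_1}\otimes_A\cdots\otimes_AL(\lambda_n)^{\iota_n}
\]
of $\bG(\CO)$ an \emph{evaluation representation}. Its \emph{highest weight} is the homomorphism $\chi_V\colon k\ps{T}\to A$ given by $\tau\mapsto\prod_j\iota_j(\lambda_j(\tau))$. Its \emph{kernel} is the annihilator of $V$ in $\Lambda$.
\end{definition}

Let $\pi\colon G\to T$ be the projection $u^-\tau u\mapsto\tau$, and let $\pi_*\colon\Lambda\to k\ps{T}$ be the induced map of $k\ps{T}$-bimodules. For an ideal $\Fp\subset k\ps{T}$, we define the two-sided ideal
\[
P(\Fp):=\{\mu\in\Lambda\mid\pi_*(\nu\mu\nu')\in\Fp\text{ for all }\nu,\nu'\in\Lambda\}.
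\]

\begin{proposition}\label{prop:eval}
Let $V$ be an evaluation representation, and let $P$ be its kernel.
\begin{enumerate}
\item[(i)] Over the fraction field of $A$, the representation $V$ of $G$ is absolutely irreducible. The ideal $P$ is non-zero, closed and prime.
\item[(ii)] We have $P=P(\Ker\chi_V)$, and $\Ker\chi_V$ is determined by $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E$ be an algebraic closure of the fraction field of $A$. Apply Lemma \ref{lem:artin} to the root subgroups. It shows that $(\iota_1,\ldots,\iota_n)$ maps $G$ and $U$ onto Zariski dense subgroups of $\bG_E^n$ and $\bU_E^n$. Hence $V_E$ is irreducible, and $V_E^U$ is the line spanned by a highest weight vector $v$.

By Burnside's theorem the image of $\Lambda$ spans $\operatorname{End}_E(V_E)$, so $P$ is prime. It is closed by continuity, and it contains a power of $\omega(U)$. All powers of $\omega(U)$ are non-zero, because $U$ contains elementary abelian subgroups of arbitrarily large rank. This proves (i).

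Let $v^*$ be the linear form which takes the value $1$ on $v$ and vanishes on the other weight spaces for $\bT^n$. Then $v^*(\mu v)=\chi_V(\pi_*\mu)$, for $\mu\in\Lambda$. The translates of $v$ and of $v^*$ span $V_E$ and its dual. Hence $P=P(\Ker\chi_V)$.

Finally, consider the set $X$ of elements $x\in\Lambda/P$ with $\omega(U)x=0$. It is non-zero since $\omega(U)$ is nilpotent modulo $P$. Its elements act on $V_E$ with image in $Ev$. Therefore $\Ker\chi_V$ is the left annihilator of $X$ in $k\ps{T}$.
\end{proof}

\subsection{The Harish-Chandra Projection}\label{sec:HC}

For $\ul d=(d_\alpha)\in\BN_0^\Delta$, let $S_{\ul d}$ be the completed tensor product over $\BF_p$ of $k$ and $|\ul d|=\sum_\alpha d_\alpha$ copies of $\CO$. It is a finite product of power series rings over finite fields. We denote the structure maps by $\iota_{\alpha,j}\colon\CO\to S_{\ul d}$, for $1\leq j\leq d_\alpha$. Consider the representation $V_{\ul d}:=\bigotimes_{\alpha,j}L(\varpi_\alpha)^{\iota_{\alpha,j}}$ over $S_{\ul d}$, and its highest weight
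\[
\chi_{\ul d}\colon k\ps{T}\longrightarrow S_{\ul d},\qquad\tau\longmapsto\prod_{\alpha,j}\iota_{\alpha,j}(\varpi_\alpha(\tau)).
\]
We set
\[
J_d:=\bigcap_{|\ul d|\leq d}\operatorname{Ann}_\Lambda(V_{\ul d}),\qquad\Fq_d:=\bigcap_{|\ul d|\leq d}\Ker\chi_{\ul d}.
\]
As $\chi_{\ul d}\circ\pi$ is a matrix coefficient of $V_{\ul d}$, we have $\pi_*(J_d)\subset\Fq_d$.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item[(i)] For every prime ideal $\mathfrak Q\subset S_{\ul d}$, the reduction of $\chi_{\ul d}$ modulo $\mathfrak Q$ is the highest weight of an evaluation representation.
\item[(ii)] The homomorphism $\chi_{\ul d}$ is finite, and $k\ps{T}/\Fq_d$ is noetherian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=S_{\ul d}/\mathfrak Q$. If $\iota_{\alpha,j}\colon\CO\to A$ is not injective, it maps $t$ to $0$ and does not contribute to the character. We group the remaining maps into classes of maps which differ by powers of Frobenius. In each class we choose the member $\iota$ of which all others are powers $\iota^{p^e}$ with $e\geq0$. The chosen maps are independent, and $\iota^{p^e}\circ\varpi_\alpha=\iota\circ(p^e\varpi_\alpha)$. This shows (i), with weights $\lambda_j\neq0$.

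By Lemma \ref{lem:artin}, the resulting character of $T$ is non-trivial unless there are no classes at all. Hence every prime ideal of $S_{\ul d}$ containing $\chi_{\ul d}(\omega(T))$ contains all $\iota_{\alpha,j}(t)$ and is maximal. Thus $S_{\ul d}/\omega(T)S_{\ul d}$ is finite, and $\chi_{\ul d}$ is finite by Nakayama's lemma.

In particular, the noetherian ring $\prod_{|\ul d|\leq d}S_{\ul d}$ is finite over its subring $k\ps{T}/\Fq_d$. By Eakin's theorem \cite{E}, such a subring is noetherian.
\end{proof}

\begin{proposition}\label{prop:HC}
For every non-zero closed two-sided ideal $I\subset\Lambda$, there is $d\geq 0$ such that $\Fq_d\subset\pi_*(I)$.
\end{proposition}

\begin{proof}
We may assume that $I\neq\Lambda$. Let $c$ be as in Theorem \ref{thm:nil}, and let $\psi\in C(T,k)$ be killed by the closed ideal $\pi_*(I)$. By duality we have to show that $\Fq_d$ kills $\psi$, for some $d$ independent of $\psi$.

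As $I$ kills $\psi\circ\pi$, the function $b\mapsto\psi(\pi(u_\alpha(b)g))$ on $t^m\CO$ is polynomial of degree $<c$, for all $g\in G$ and $\alpha\in\Delta$. By \eqref{sl2} we have, for $\tau\in T$,
\[
\pi\big(u_\alpha(b)\,u_{-\alpha}(t^m)\,\tau\big)=\alpha^\vee(1+t^mb)\,\tau .
\]
We regard $\psi$ as a function on the additive group $W=(t^m\CO)^\Delta$ via the coordinates $\varpi_\alpha-1$. We have shown that, in each variable separately, $\psi$ has degree $<c$ on the cosets of $t^{2m}\CO$. Hence $\psi$ is annihilated by $\omega(t^mW)^{c|\Delta|}$ acting by translations. Since $W/t^mW$ is a finite $p$-group, a power of $\omega(W)$ lies in the ideal generated by $\omega(t^mW)$. Therefore $\psi$ is polynomial on $W$, of degree at most some $d$ which does not depend on $\psi$.

A locally constant polynomial function of degree $\leq d$ on $W$ factors over a finite $\BF_p$-vector space. There it is a linear combination of monomials of degree $\leq d$. Consequently $\psi$ is a linear combination of products of at most $d$ functions $\ell\circ\varpi_\alpha$, with $\ell\colon\CO\to k$ continuous and additive. Each such product is the composite of some $\chi_{\ul d}$, where $|\ul d|\leq d$, with a continuous linear form. It is therefore killed by $\Fq_d$.
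\end{proof}

\begin{theorem}\label{thm:PI}
Every non-zero closed two-sided ideal $I\subset\Lambda$ contains a power of some $J_d$. In particular, $\Lambda/I$ satisfies a polynomial identity.
\end{theorem}

\begin{proof}
We may assume that $I\neq\Lambda$, and use $R$ and $M$ from Section \ref{sec:2}. Let $c$ and $d$ be as in Theorem \ref{thm:nil} and Proposition \ref{prop:HC}, and write $J=J_d$ and $\Fq=\Fq_d$. Then $J\subset I+\Ker\pi_*$.

We claim that every non-zero profinite $R$-module $Y$ contains a non-zero element annihilated by $J$. Let $\Fn$ be the kernel of $k\ps{U^-T}\to k\ps{T}$. Since $T$ normalizes $U^-$, we have $\Fn^c\subset I$. If $y\in Y$ is fixed by $U$, then $Jy\subset(\Ker\pi_*)y\subset\Fn y$. Moreover, every non-zero submodule of $Y$ has a non-zero $U$-fixed vector, because $\omega(U)^c\subset I$.

If the claim were false, we could thus choose non-zero $U$-fixed vectors $y_0,y_1,\ldots$ with $y_{i+1}\in Jy_i$. This gives $y_c\in\Fn^cy_0=0$, which is absurd.

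By Proposition \ref{prop:finite} and Lemma \ref{lem:S} (ii), the right $k\ps{T}$-module $M/M\Fq$ is noetherian. Its closed sub-bimodules of elements annihilated by $J^i$ therefore stabilize. By the claim, the quotient by their union is zero. Hence $J^eM\subset M\Fq$, for some $e$.

Furthermore, $M/\omega(U^-)M=k\ps{T}/\pi_*(I)$ is annihilated by $\Fq$. This gives $M\Fq\subset\omega(U^-)M$, and then
\[
J^{ec}M\subset M\Fq^c\subset\omega(U^-)^cM=0 .
\]
From \eqref{eq:powers} and $\omega(U)^c\subset I$ we conclude that $J^{ec^2}\subset I$.

The ring $\Lambda/J$ embeds into a finite product of matrix rings over commutative rings. It thus satisfies a standard identity, and a power of this identity holds in $\Lambda/I$.
\end{proof}

\subsection{The Classification}

\begin{theorem}\label{thm:primes}
The ring $\Lambda$ is prime. The map $\Fp\mapsto P(\Fp)$ is a bijection from the set of ideals $\Ker\chi_V$, for $V$ an evaluation representation, onto the set of non-zero closed prime ideals of $\Lambda$. It sends $\Ker\chi_V$ to the kernel of $V$.
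\end{theorem}

\begin{proof}
By Theorem \ref{thm:nil}, the closed product of two non-zero two-sided ideals contains a power of $\omega(U)$. It is therefore non-zero, and $\Lambda$ is prime. In view of Proposition \ref{prop:eval}, only the surjectivity remains to be shown.

Let $P$ be a non-zero closed prime ideal and $R=\Lambda/P$. By Theorem \ref{thm:nil}, the sets
\[
X:=\{x\in R\mid\omega(U)x=0\},\qquad X^-:=\{y\in R\mid y\,\omega(U^-)=0\}
\]
are non-zero. They are stable under left and right multiplication by $k\ps{T}$, respectively. We have
\begin{equation}\label{eq:sandwich}
y\,\mu\,x=y\,\pi_*(\mu)\,x\qquad\text{for $y\in X^-$, $\mu\in\Lambda$, $x\in X$.}
\end{equation}
Indeed, this is clear for $\mu\in G$, and it follows in general by linearity and continuity.

Consider the ideal $\Fp:=\{a\in k\ps{T}\mid X^-aX=0\}$. It is proper by \eqref{eq:sandwich}, as $R$ is prime. If $ab\in\Fp$, then \eqref{eq:sandwich} gives
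\[
(X^-a)\,R\,(bX)=X^-ab\,k\ps{T}X=0 .
\]
Hence $X^-a=0$ or $bX=0$, which shows that $\Fp$ is prime.

Again by \eqref{eq:sandwich}, an element $\mu$ lies in $P(\Fp)$ if and only if $X^-R\mu RX=0$. Since $R$ is prime, this is equivalent to $\mu\in P$. Thus $P=P(\Fp)$, and in particular $\pi_*(P)\subset\Fp$.

By Proposition \ref{prop:HC}, the ideal $\Fp$ contains some $\Fq_d$, and hence some $\Ker\chi_{\ul d}$. As $\chi_{\ul d}$ is finite, $\Fp$ is the preimage of a prime ideal of $S_{\ul d}$. By Lemma \ref{lem:S} (i), it is of the form $\Ker\chi_V$.
\end{proof}

\section{Open Subgroups and Smooth Representations}

\subsection{Open Subgroups of \texorpdfstring{$\bG(\CO)$}{G(O)}}

Let $H\subset\bG(\CO)$ be an open subgroup. Its centre $Z$ is its intersection with the centre of $\bG(F)$. It is contained in $\bT(\BF_q)$, so its order is prime to $p$.

We choose $m$ such that $G\subset H$. Then $k\ps{H}$ is a crossed product of $\Lambda$ with the finite group $H/G$. We use two results of Lorenz and Passman \cite{LP} on such crossed products:
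\begin{enumerate}
\item For a prime ideal $P\subset k\ps{H}$, the ideal $P\cap\Lambda$ is the intersection of the $H$-conjugates of a prime ideal of $\Lambda$.
\item If $P_1\subsetneq P_2$ are prime ideals of $k\ps{H}$, then $P_1\cap\Lambda\neq P_2\cap\Lambda$.
\end{enumerate}

\begin{theorem}\label{thm:open}
The closed prime ideals of $k\ps{H}$ are precisely
\begin{enumerate}
\item[(i)] the ideals generated by a maximal ideal of $k[Z]$, and
\item[(ii)] the annihilators of the representations $V\otimes\rho$, where $V$ is an evaluation representation and $\rho$ is an irreducible smooth representation of $H$ over $\overline k$. Here the tensor product is formed over an algebraic closure of the fraction field of $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (ii), the representation $\rho$ factors over a finite quotient of $H$. By Proposition \ref{prop:eval} (i), $V$ remains absolutely irreducible on every open subgroup. Hence $V\otimes\rho$ is irreducible, and its annihilator is closed and prime.

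For (i), let $k'$ be the compositum of $k$ and $\BF_q$. A maximal ideal of $k[Z]$ is the kernel of a character $\varepsilon\colon Z\to\BF_q^\times$, and $\varepsilon$ is the restriction of a dominant weight $\lambda$. Let $L$ be the simple $\bG$-module whose highest weight is the highest root. Over $k'\ps{z_0,\ldots,z_n}$, with $\iota_j(t)=z_j$, consider the evaluation representations
\[
V_n=L(\lambda)^{\iota_0}\otimes L^{\iota_1}\otimes\cdots\otimes L^{\iota_n}.
\]
Let $C_n\subset C(H/Z,k')$ be spanned by the products of $n$ coefficients of matrix entries of $L^{\iota_1}$.

We have $1\in C_{n_0}$, for some $n_0\geq1$. Indeed, a norm form over $\BF_q$ in the entries modulo $t$ has no zero on $H$, and we may take its $(q-1)$-st power. As $n$ runs over the multiples of $n_0$, the $C_n$ therefore increase and their union is an algebra. It separates the points of $H/Z$, since only central elements act on $L$ by scalars. Thus the union is $C(H/Z,k')$.

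The coefficients of the matrix entries of $L(\lambda)^{\iota_0}$ transform by $\varepsilon$ under $Z$ and have no common zero. Consequently the annihilators of these $V_n$ form a decreasing chain of prime ideals. Its intersection consists of the measures which kill all functions transforming by $\varepsilon$. This intersection is the ideal in (i), which is therefore closed and prime. It meets $\Lambda$ trivially, because $Z\cap G=1$.

Conversely, let $P\subset k\ps{H}$ be a closed prime ideal and $I=P\cap\Lambda$. As $k[Z]$ is central and semisimple, $P$ contains an ideal of type (i). If $I=0$, the two ideals are equal by (2).

Otherwise, write $I$ as the intersection of the conjugates of a prime ideal $Q\neq0$, as in (1). If there is more than one conjugate, $Q$ is the annihilator modulo $I$ of the intersection of the others. Hence $Q$ is closed in any case. By Theorem \ref{thm:primes}, it is the kernel of an evaluation representation $V$. Since $V$ extends to $H$, the ideal $Q$ is $H$-stable, and so $I=Q$.

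The annihilator of the induced representation $V\otimes\overline k[H/G]$ is $k\ps{H}I\subset P$. Using a composition series of $\overline k[H/G]$ and the primality of $P$, we find that $P$ contains the annihilator of $V\otimes\rho$, for some composition factor $\rho$. Both prime ideals meet $\Lambda$ in $I$, so they agree by (2).
\end{proof}

\subsection{Smooth Representations of \texorpdfstring{$\bG(F)$}{G(F)}}

\begin{corollary}\label{cor:smooth}
Let $Y$ be a smooth representation of $\bG(F)$ over $k$. If $Y$ is not a faithful $\Lambda$-module, then $\bG(F)$ acts trivially on $Y$.
\end{corollary}

\begin{proof}
We may assume that $Y\neq0$. The annihilator of $Y$ is a closed two-sided ideal, so $\omega(U)^cY=0$, for some $c$, by Theorem \ref{thm:nil}. Every finite subset of $\bU(F)$ is conjugate under $\bT(F)$ to a subset of $U$. Hence $(u_1-1)\cdots(u_c-1)$ annihilates $Y$, for all $u_i\in\bU(F)$.

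In a smooth representation, a vector fixed by $\bU(F)$ is fixed by $\bG(F)$. Indeed, for $\beta>0$, its stabilizer contains $u_{-\beta}(x)$, for some $x\neq0$. It then contains the lift $u_\beta(-x^{-1})u_{-\beta}(x)u_\beta(-x^{-1})$ of the reflection in $\beta$, and thus all of $u_{-\beta}(F)$.

Applying this $c$ times, we obtain a finite filtration of $Y$ by subrepresentations with trivial action on the subquotients. The image of $\bG(F)$ in $\operatorname{Aut}(Y)$ is therefore nilpotent. As $\bG(F)$ is perfect, this image is trivial.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} K. Ardakov, \emph{Prime ideals in nilpotent Iwasawa algebras}, Invent. Math. \textbf{190} (2012), 439--503.

\bibitem{AB} K. Ardakov and K. A. Brown, \emph{Ring-theoretic properties of Iwasawa algebras: a survey}, Doc. Math., Extra Volume Coates (2006), 7--33.

\bibitem{AW} K. Ardakov and S. Wadsley, \emph{Verma modules for Iwasawa algebras are faithful}, M\"unster J. Math. \textbf{7} (2014), 5--26.

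\bibitem{AWZ} K. Ardakov, F. Wei and J. J. Zhang, \emph{Reflexive ideals in Iwasawa algebras}, Adv. Math. \textbf{218} (2008), 865--901.

\bibitem{BS} R. Biswal and S. J. Sierra, \emph{Ideals in enveloping algebras of affine Kac--Moody algebras}, arXiv preprint (2021).

\bibitem{BT} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. \textbf{97} (1973), 499--571.

\bibitem{CP} V. Chari and A. Pressley, \emph{Weyl modules for classical and quantum affine algebras}, Represent. Theory \textbf{5} (2001), 191--223.

\bibitem{D} M. Duflo, \emph{Sur la classification des id\'eaux primitifs dans l'alg\`ebre enveloppante d'une alg\`ebre de Lie semi-simple}, Ann. of Math. \textbf{105} (1977), 107--120.

\bibitem{E} P. M. Eakin, \emph{The converse to a well known theorem on Noetherian rings}, Math. Ann. \textbf{177} (1968), 278--282.

\bibitem{JM} D. Jakeli\'c and A. Moura, \emph{Finite-dimensional representations of hyper loop algebras}, Pacific J. Math. \textbf{233} (2007), 371--402.

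\bibitem{K} I. Kaplansky, \emph{The Weierstrass theorem in fields with valuations}, Proc. Amer. Math. Soc. \textbf{1} (1950), 356--357.

\bibitem{La} S. Lang, \emph{Algebra}, revised third edition, Graduate Texts in Mathematics \textbf{211}, Springer, 2002.

\bibitem{Li} G. Linden, \emph{Equivariant vector bundles on the Drinfeld upper half space over a local field of positive characteristic}, arXiv preprint (2023).

\bibitem{LP} M. Lorenz and D. S. Passman, \emph{Prime ideals in crossed products of finite groups}, Israel J. Math. \textbf{33} (1979), 89--132.

\bibitem{Ma} S. Mann, \emph{Faithfulness of generalised Verma modules for Iwasawa algebras}, arXiv:2202.08170.

\bibitem{St} R. Steinberg, \emph{Lectures on Chevalley groups}, University Lecture Series \textbf{66}, Amer. Math. Soc., 2016.

\end{thebibliography}

\end{document}
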